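\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\zz{\mathbb Z}
\def\nn{\mathbb N}
\def\rr{\mathbb R}
\def\qq{\mathbb Q}
\def\DD{\mathbb D}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cY{\mathcal Y}
\def\ve{\varepsilon}
\def\one{\mathbf 1}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}

\title{Multitiling by concrete polytopes is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Garber and Pak used the Dehn invariant to find \emph{concrete lattice polytopes} which do not multitile~$\rr^3$. We prove that it is undecidable whether a concrete lattice polytope multitiles~$\rr^3$, even if it is centrally symmetric, is scissors congruent to a cube, and has a certain fixed normal fan. Moreover, every computable obstruction to multitiling misses infinitely many counterexamples of this kind.
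\end{abstract}

\maketitle

\section{Introduction}

A counterexample to a proposed characterization usually invites a repair: one finds the invariant responsible, adds it to the hypotheses, and asks again. In this paper we show that for the conjecture of Brandolini, Colzani, Robins and Travaglini on concrete polytopes, no such repair can describe the polytopes which multitile the space. The proof uses \emph{Hadwiger invariants}, \emph{group rings of rotations} and a \emph{$p$-adic ping-pong argument}.

All polytopes are convex. For a lattice polytope $P\subset\rr^3$, let $\chi(P)$ be the sum of the normalized solid angles of $P$ at the points of $\zz^3$. One calls $P$ \emph{concrete} if its \emph{volume defect} $\delta(P):=\chi(P)-\vol(P)$ vanishes, and \emph{super concrete} if in addition $P$ is scissors congruent to a cube. A \emph{multitiling} by $P$ is a family of congruent copies of $P$ which covers almost every point exactly $k$ times, for some $k\ge1$. It is \emph{periodic} if it is invariant under three independent translations. Our results hold whether or not repeated tiles are allowed.

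It was conjectured in~\cite{BCRT}, see also~\cite{MR}, that all concrete polytopes multitile. Garber and Pak refuted this.

\begin{thm}[\cite{GP}]\label{t:GP}
For every $N$, some concrete lattice polytope with more than $N$ vertices does not multitile~$\rr^3$.
\end{thm}

Their examples have nonzero Dehn invariant, and they conjectured that super concrete examples exist too \cite[\S5.4]{GP}. Our main result shows that such examples can simulate any computation.

\begin{thm}\label{t:main}
Let $\cH\subseteq\nn$ be recursively enumerable, and let $N\ge1$. There is an algorithm which, given $m\in\nn$, produces a centrally symmetric super concrete lattice polytope $P_m\subset\rr^3$ such that:
\begin{enumerate}
\item if $m\in\cH$, then $P_m$ has a periodic multitiling;
\item if $m\notin\cH$, then $P_m$ has no multitiling at all.
\end{enumerate}
All $P_m$ have the same normal fan, and they have more than $N$ vertices.
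\end{thm}

Call an algorithm an \emph{obstruction} if it takes a lattice polytope as input, and halts only when this polytope does not multitile.

\begin{cor}\label{c:main}
It is undecidable whether a super concrete lattice polytope multitiles~$\rr^3$. For every obstruction, there are infinitely many super concrete lattice polytopes which do not multitile~$\rr^3$, and on which the obstruction does not halt.
\end{cor}

\section{Background and the idea of the reduction}

A polytope which multitiles by translations is centrally symmetric with centrally symmetric facets, and for rational polytopes the converse holds~\cite{GRS}. Lev and Liu~\cite{LL} characterized multitiling along a given lattice by invariants of Hadwiger type. Much less is known when rotations are allowed. The Dehn invariant $\DD(P)$ must vanish, by an argument going back to Debrunner and M\"urner, see~\cite[\S2]{GP}. For $k=1$ this is not sufficient, even for tetrahedra~\cite{CS}.

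Undecidability is familiar for ordinary tilings. Building on work of Greenfeld and Tao~\cite{GT}, among others, Demaine and Langerman~\cite{DL} recently proved it for a single polycube in~$\rr^3$. Such reductions use the shape of a nonconvex tile to enforce matching rules. Our tile is convex, and its copies may overlap any number of times, so we need a different mechanism.

Let $h$ be an element of the group ring $\qq[\SO(3)]$. A \emph{positive annihilator} of $h$ is a nonzero finitely supported function $\mu:\SO(3)\to\rr_{\ge0}$ with $\mu h=0$. If one exists, then one exists with integer values and with support in the group generated by the support of~$h$. Indeed, restrict $\mu$ to a left coset, translate, and note that the constraints are rational. We say that $h$ is \emph{balanced} if $h\ne0$ and its coefficients add up to zero.

\begin{prop}\label{p:alg}
Let $\cH\subseteq\nn$ be recursively enumerable. There are a finite set $E\subset\SO(3,\qq)$ and a computable sequence of balanced elements $h_m$ supported on $E$, such that $h_m$ has a positive annihilator if and only if $m\in\cH$.
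\end{prop}

\begin{prop}\label{p:geo}
Fix $N$ and a finite set $E\subset\SO(3,\qq)$. From a balanced $h$ supported on $E$ one can compute a centrally symmetric super concrete lattice polytope $P(h)$, with more than $N$ vertices and with normal fan independent of $h$, such that the following are equivalent:
\begin{enumerate}
\item[(i)] $h$ has a positive annihilator;
\item[(ii)] $P(h)$ has a periodic multitiling;
\item[(iii)] $P(h)$ has a multitiling.
\end{enumerate}
\end{prop}

One should think of $\mu(\gamma)$ as the density of tiles in orientation $\gamma$. The equation $\mu h=0$ then says that the edges of the tiles cancel. The main geometric difficulty is to show that every multitiling by $P(h)$ uses only finitely many orientations. The two propositions are proved independently, each with its own notation.

\section{Positive annihilators}\label{s:alg}

Inequalities between vectors, and between Laurent polynomials, are understood coefficientwise. We write $y_+=\max(y,0)$, and $\one$ for the all-ones vector.

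\subsection{Linear inequalities}
We start with a standard simulation by piecewise linear maps, cf.~\cite{SS}.

\begin{lemma}\label{l:machine}
There are a rational matrix $A$ of $\ell^1$ operator norm at most $\frac14$, and computable rational vectors $b=b(m)\ge0$ with $\|b\|_1\le1$, such that the sequence $y_0=b$, $y_{t+1}=(Ay_t)_+$ reaches $0$ if and only if $m\in\cH$.
\end{lemma}

\begin{proof}
Take a counter machine which halts on input $m$ exactly when $m\in\cH$, and empties its counters before halting~\cite{Min}. Each instruction either increments a counter, or branches on whether a counter is zero and decrements it if it is not. Let $y$ list the counters $c_i$, the indicators $e_s$ of the nonhalting states, and the numbers $z_s=(e_s-c_i)_+$ for the states $s$ which test a counter $c_i$. The next values of $c_i$ and $e_s$ are linear functions of $y$. Thus one step has the form $y\mapsto(Ay)_+$, and the halting configuration is $y=0$. Positive rescaling of $A$ and of the initial vector gives the norm bounds.
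\end{proof}

Linear programming duality now removes the nonlinearity.

\begin{lemma}\label{l:system}
There are integers $I,n$ with the following property. Given $m$, one can compute $e_{ij}\in\qq[T^{\pm1}]$ with exponents in $[-3,3]$, such that the system
\begin{equation}\label{e:system}
x_1=1,\qquad \sum_{j=1}^n e_{ij}\,x_j\ge0\quad(1\le i\le I)
\end{equation}
has no solution in $\rr[T^{\pm1}]$ if $m\notin\cH$. If $m\in\cH$, it has a solution in $\rr[T]$ such that $x_j(1)=8$ for $j\ge2$, and the coefficient of $T^k$ in each $x_j$ lies in $[0,12(3/4)^k]$.
\end{lemma}

\begin{proof}
Let $\iota_t$ be the indicator of $t=0$. Consider nonnegative finitely supported sequences, indexed by $t\in\zz$, of vectors $y_t,\lambda_t$ and numbers $\omega_t,\zeta_t,\beta_t$, subject to
\begin{gather}
y_t\ge Ay_{t-1}+\iota_tb,\qquad
\lambda_t\le\omega_t\one+A^\top\lambda_{t+1},\qquad
\omega_t\le\tfrac12\omega_{t-1}+2\iota_{t+1},\label{e:lp1}\\
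\zeta_t\le2\iota_t,\qquad \zeta_t\le b\cdot\lambda_t,\qquad
\one\cdot y_t+\beta_t\le2\beta_{t-1}+\zeta_t.\label{e:lp2}
\end{gather}
For all finitely supported $y$ and $\lambda$ we have
\begin{equation}\label{e:gap}
\sum_t2^{-t}\one\cdot y_t-b\cdot\lambda_0
=\sum_t\lambda_t\cdot(y_t-Ay_{t-1}-\iota_tb)+\sum_ty_t\cdot(2^{-t}\one+A^\top\lambda_{t+1}-\lambda_t).
\end{equation}

Suppose there is a solution. Then $\omega_t\le2^{-t}$, so all terms on the right of \eqref{e:gap} are nonnegative. Summing the last inequality of \eqref{e:lp2} with weights $2^{-t}$ shows that the left side is at most zero. Hence all these terms vanish. Downward induction gives $\lambda_t\le2^{1-t}\one$, so the vector $2^{-t}\one+A^\top\lambda_{t+1}$ is strictly positive. Thus $y_{t,i}>0$ forces $\lambda_{t,i}>0$, which forces $y_{t,i}=(Ay_{t-1}+\iota_tb)_i$. We conclude that $y_t=(Ay_{t-1}+\iota_tb)_+$ for all $t$. Since $y$ has finite support, it vanishes for $t<0$, and $m\in\cH$ by Lemma~\ref{l:machine}.

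Conversely, let $m\in\cH$. Let $y$ be the sequence of Lemma~\ref{l:machine}, supported in $[0,t_*)$. Put $\omega_t=2^{-t}$ for $-1\le t\le t_*$. By downward recursion, put $\lambda_{t,i}=2^{-t}+(A^\top\lambda_{t+1})_i$ when $y_{t,i}>0$. Put $\zeta_0=b\cdot\lambda_0$, and $\beta_t=\sum_{t'>t}2^{t-t'}\one\cdot y_{t'}$ for $t\ge0$. Let all other entries be zero. Every entry with index $t$ lies in $[0,2^{1-t}]$, and the right side of \eqref{e:gap} vanishes. It follows that \eqref{e:lp1} and \eqref{e:lp2} hold.

Now encode each scalar sequence $(\xi_t)$ as an unknown $x_j=\sum\xi_tT^{2t+2}$, $j\ge2$. Our constraints, including nonnegativity, take the form \eqref{e:system} with exponents in $\{-2,0,2\}$. Add $C(T^{-1}+T+T^3)$ to every $e_{i1}$, where $C$ is eight times the sum of the absolute values of all coefficients. The even parts of a solution of the new system solve the old one. If $m\in\cH$, the solution above has $x_j(1)\le8$, and adding $(8-x_j(1))T$ to $x_j$ for $j\ge2$ gives the required solution of the new system.
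\end{proof}

\subsection{A single equation}
For $f\in\rr[Y^{\pm1}]$, write $\bar f(Y)=f(Y^{-1})$ and $\Sigma_f(g)=gf+\bar g\bar f$.

\begin{lemma}\label{l:single}
Given $m$, one can compute $f,f',p\in\qq[Y^{\pm1}]$, with exponents bounded independently of $m$, such that $f(1)>0$, $p\ge0$, $\Sigma_{f'}(p)=1$, and
$$m\in\cH\quad\Longleftrightarrow\quad \Sigma_f(\mu)=1\ \text{ for some }\mu\in\rr[Y^{\pm1}]\text{ with }\mu\ge p.$$
\end{lemma}

\begin{proof}
Let $s=2n+1$. Extend the array $e_{ij}$ to $0\le i\le I$, $0\le j\le s$, by $e_{0,s-1}=1$ and zeros elsewhere. Put
$$D_i=3s(i+1),\quad D=3s(I+2),\quad L=10D,\quad W=Y^{4L},\quad T=W^2.$$
Every Laurent polynomial is uniquely a sum $g=\sum_{-2L\le\ell<2L}g_\ell(W)Y^\ell$. We call $g_\ell$ its \emph{layer}~$\ell$, and say that $g$ \emph{lives in} a set if its other layers vanish. The unknowns and the inequalities of \eqref{e:system} will occupy separate layers.

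Let $\Omega_0$ be the set of integers in $[-D,D]$ outside the \emph{holes} $[D_i-s,D_i]$, $0\le i\le I$. Define
\begin{gather*}
\gamma=W^{-1}-W,\qquad J=\sum_{|t|\le6}W^t,\qquad q_*=J\sum_{\ell\in\Omega_0}Y^\ell,\qquad
q=q_*+\tau\sum_{i,j}e_{ij}(T)Y^{D_i-j},\\
\sigma=\ve(2-Y-Y^{-1})+\kappa,\qquad f=\gamma q+\sigma,\\
\varphi=48(1+Y^s)+Y+8(Y^2+\dots+Y^n),\qquad a=Y^L(\varphi-Y)\bar q+Y^{-L}\bar\varphi\,\bar q.
\end{gather*}
Here $\ve,\kappa,\tau$ are positive rationals to be chosen, so $f(1)=\kappa>0$. The extreme exponents of $f$ are $\pm\Delta$, where $\Delta=28L+D$. Let $U$ be the space of polynomials with exponents in $[-\Delta,\Delta]$; it contains $a$. Let $V$ be the space of polynomials $g=\bar g$ with exponents in $[-2\Delta,2\Delta]$. Note that $\dim U=\dim V$.

\smallskip\noindent\emph{Step 1: choice of constants.}
Let $f_*$ be $f$ with $\kappa=\tau=0$. Then $f_*=(1-Y)k$, where
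$$k=W^{-1}(1+Y+\dots+Y^{8L-1})\,q_*+\ve(1-Y^{-1}).$$
For $\ve<1$, the coefficients of $k$ at $-\Delta,\dots,\Delta-1$ are all positive. A common root of $k$ and $\bar k$ is therefore a root $z\ne1$ of $f_*-\bar f_*=\gamma(q_*+\bar q_*)$. Each such $z$ is a root of $f_*$ for at most one $\ve$. So we may fix $\ve<1/30$ for which $k$ and $\bar k$ are coprime.

The equation $\Sigma_{f_*}(g)=0$ reads $gk=Y^{-1}\bar g\bar k$. Its solutions in $U$ are the scalar multiples of $p_*=(1+Y^{-1})\bar k$, all of whose $2\Delta+1$ coefficients are positive. Hence $\Sigma_{f_*}(U)$ is the hyperplane $\{g(1)=0\}$ in $V$. Thus the map
$$U\times\rr\to V,\qquad(g,t)\mapsto\Sigma_{f_*+\kappa}(g)+t(p_*+\bar p_*)$$
is onto at $\kappa=0$. For $\kappa$ near $0$, the polynomial $1$ has a preimage $(g_\kappa,t_\kappa)$ continuous in $\kappa$, and evaluation at $Y=1$ gives $t_0>0$. Since $\Sigma_{f_*+\kappa}(p_*)=\kappa(p_*+\bar p_*)$, the polynomial $p'=g_\kappa+t_\kappa p_*/\kappa$ satisfies $\Sigma_{f_*+\kappa}(p')=1$. Fix $\kappa<1/30$ so small that all $2\Delta+1$ coefficients of $p'$ are positive. These choices do not depend on $m$.

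If $g$ has extreme exponents $\pm\Delta$ and is coprime to $\bar g$, then $\Sigma_g:U\to V$ is bijective, because an element of the kernel must be a scalar multiple of $\bar g$. This applies to both $f_*+\kappa$ and $p'$. By continuity, for small $\tau>0$ the polynomials
$$p=\Sigma_f^{-1}(1)-\tau a,\qquad f'=\Sigma_p^{-1}(1)$$
are well defined in $U$, and $p\ge0$. Search for such a rational $\tau$, also requiring that $\tau$ times the sum of the absolute values of all coefficients of all $e_{ij}$ be at most $\frac12$.

Substitute $\mu=p+\tau\nu$. The condition in the lemma becomes $\nu\ge0$, $\Sigma_f(\nu)=\Sigma_f(a)$. As $f$ and $\bar f$ are coprime, it can be met if and only if
\begin{equation}\label{e:nu}
\nu=a-C\bar f\ge0\quad\text{for some } C\in\rr[Y^{\pm1}] \text{ with }\bar C=-C.
\end{equation}

\smallskip\noindent\emph{Step 2: in \eqref{e:nu} we must have $C=Y^Lc-Y^{-L}\bar c$, where $c$ lives in $[0,s]$.}
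The polynomial $a$ lives in $\Omega=\pm[L-D,L+D+s]$, and $\nu+\bar\nu=a+\bar a+\gamma C(q+\bar q)$. So the layers of $\nu+\bar\nu$ outside $\Omega$ vanish at $W=1$. Being nonnegative, they are zero. Hence $C\bar f=a-\nu$ and $Cf=\bar\nu-\bar a$ live in $\Omega$.

Both $f$ and $\bar f$ live in $[-D,D]$ and have nonzero layers $\pm D$. Treat $W$ and $Y$ as independent in their layer expansions. They are still coprime over $\rr(W)$: by Gauss's lemma, a common factor would specialize to a common factor in $\rr[Y^{\pm1}]$, which is not a monomial since $2D<4L$. So there are $\alpha,\beta$ living in $[-D,D]$ such that $\alpha f+\beta\bar f$ is a nonzero element of $\rr[W^{\pm1}]$. Thus $C$ lives within distance $D$ of $\Omega$, and $C=Y^Lc-Y^{-L}\bar c$ with $c$ living in $[-2D,2D+s]$. The products $Y^Lcf$ and $Y^{-L}\bar cf$ occupy disjoint layers, so $cf$ lives in $[-D,D+s]$. Comparing extreme layers proves the claim.

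\smallskip\noindent\emph{Step 3: the layers of $\nu$.}
For any $c$ living in $[0,s]$, put $x=\varphi+\gamma c$ and $x'=x-Y$. Then $\nu=Y^L\nu'+Y^{-L}\overline{\nu''}$, where
$$\nu'=x'\bar q-\sigma c,\qquad \nu''=xq+\sigma c$$
live in $[-D,D+s]$. So $\nu\ge0$ if and only if $\nu',\nu''\ge0$. Since $\sigma c$ lives in $[-1,s+1]$, we have
\begin{equation}\label{e:layers}
\nu''_{D_i}=\tau\sum_je_{ij}\,x_j,\qquad \nu'_{s-D_i}=\tau\sum_j\bar e_{i,s-j}\,x'_j\qquad(0\le i\le I).
\end{equation}
Suppose \eqref{e:nu} holds. Then $\nu'_{s-D_0}=\tau(x_1-1)=\tau\gamma c_1$ is nonnegative and vanishes at $W=1$, so $x_1=1$. By \eqref{e:layers}, the even parts of $x_1,\dots,x_n\in\rr[W^{\pm1}]$ solve \eqref{e:system}. Hence $m\in\cH$.

Conversely, let $m\in\cH$. Take the solution $x_1,\dots,x_n$ of Lemma~\ref{l:system}, say of degree at most $d$. Put $x_{n+1}=\dots=x_{2n}=0$, and
$$x_0=x_s=w:=12\sum_{0\le t<d}(3T/4)^t+48(3T/4)^d.$$
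Then $0\le x_j\le w$ and $x_j(1)=\varphi_j$ for all $j$. So $c_j=W(x_j-\varphi_j)/(1-T)$ is a polynomial, and $x=\varphi+\gamma c$. Up to sign, the coefficients of $c_j$ are tail sums of those of $x_j$, whence $|c_j|\le3Ww$. The layers \eqref{e:layers} are nonnegative by \eqref{e:system}, and because $x'_1=x_{n+1}=\dots=x_{2n}=0$.

Consider any other layer $\ell\in[-D,D+s]$ of $\nu''$. At least one of $\ell,\ell-s$ lies in $\Omega_0$, so $xq_*$ contributes at least $Jw$ to it. In absolute value, the terms with $\tau$ contribute at most $Jw/2$, and $\sigma c$ contributes at most $3(4\ve+\kappa)Jw\le Jw/2$. Thus $\nu''\ge0$. The same argument with $-\Omega_0$ gives $\nu'\ge0$.
\end{proof}

\subsection{Rotations}
The equation in Lemma~\ref{l:single} is inhomogeneous, whereas $\mu h=0$ is homogeneous. The constant term will come from a leaf of a tree.

\begin{proof}[Proof of Proposition~\ref{p:alg}]
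Let $X$ and $Y$ be the rotations by $\arccos\frac35$ about the first and third coordinate axes. They freely generate a free group $F$, see~\cite{Sw}. Let $S$ and $R$ be the half-turns about the first and third axes. They commute and normalize $F$, so $G=\<X,Y,R,S\>=F\rtimes\<R,S\>$. The element $S'=XR$ is an involution commuting with $S$. Put $K=\<Y,R,S\>$ and $B=\<S,S'\>$, so that $K\cap B=\<S\>$.

Form a graph with vertex set $G/K$ and edge set $G/B$, where $gB$ joins $gK$ to $gS'K$. Each edge is $gB$ for a unique $g\in F$, and it joins $gK$ to $gXK$. So the graph is the Cayley tree of $F$ with all $Y$-edges contracted. In particular, it is a tree.

Let $e_\pm=(1\pm R)/2$. With $f,f',p$ from Lemma~\ref{l:single}, define
$$\theta=(fe_++f'e_-)(1+S),\qquad h'=\theta(1-S'),\qquad h''=\bar p\,e_-(1-S).$$
Put $h_m=h'h'^*+h''h''^*$, where $*$ inverts group elements. This element is balanced, and its support lies in a finite set independent of $m$. The coefficient of the identity in $\mu h_m\mu^*$ is $\|\mu h'\|_2^2+\|\mu h''\|_2^2$. Hence $\mu h_m=0$ if and only if $\mu h'=\mu h''=0$.

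Every $\mu\in\rr[K]$ is uniquely a sum $\sum_\pm(\mu_1^\pm+\mu_2^\pm S)e_\pm$ with $\mu_i^\pm\in\rr[Y^{\pm1}]$. It is nonnegative exactly when $\mu_i^+\ge|\mu_i^-|$ for $i=1,2$. Since $SY=Y^{-1}S$, the equations $\mu\theta=1+S$, $\mu h''=0$ are equivalent to
\begin{equation}\label{e:leaf}
\mu_1^+f+\mu_2^+\bar f=1,\qquad \mu_1^-f'+\mu_2^-\overline{f'}=1,\qquad \mu_1^-\bar p=\mu_2^-p.
\end{equation}
As $\Sigma_{f'}(p)=1$, the last two say that $\mu_1^-=p$ and $\mu_2^-=\bar p$. If $\mu\ge0$ solves \eqref{e:leaf}, then $g=\frac12(\mu_1^++\overline{\mu_2^+})$ satisfies $g\ge p$ and $\Sigma_f(g)=1$. Given such a $g$, we can conversely take $\mu_1^+=g$, $\mu_2^+=\bar g$. Thus \eqref{e:leaf} has a solution $\mu\ge0$ if and only if $m\in\cH$. In that case $(1+S')\mu$ is a positive annihilator of $h_m$.

Finally, let $\mu\in\rr[G]$ be a positive annihilator of $h_m$. Then $\mu\theta$ is right invariant under $B$, so it is a finitely supported function on the edges of the tree. It is nonzero, since the coefficients of $\theta$ add up to $2f(1)>0$. Some vertex is therefore incident with exactly one edge of its support. After a left translation, the vertex is $K$ and the edge is $B$. Then $(\mu|_K)\theta=t(1+S)$ with $t\ne0$, and $t>0$ by adding coefficients. Also $(\mu|_K)h''=0$. Hence $t^{-1}\mu|_K$ solves \eqref{e:leaf}, and $m\in\cH$.
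\end{proof}

\section{Edge measures}

A \emph{frame} is a matrix $F\in\SO(3)$, with columns denoted by $u,w,v$. Write $P^v$ for the face of $P$ which maximizes the scalar product with $v$. Define a signed measure
$$\eta_P(F):=\sum_{a,b=\pm1}ab\cdot\bigl(\text{length measure on }(P^{av})^{bw}\bigr).$$
These are the leg measures used for translational multitilings in~\cite{GKRS}. The measure $\eta_P(F)$ is zero unless $P$ has a facet normal to $v$ with an edge parallel to $u$; we then call $F$ a \emph{frame of}~$P$. If $P=-P$, then $\eta_P(F)$ is even. Its total mass $H_P(F)$ is a \emph{Hadwiger invariant}. It is Minkowski additive in $P$, vanishes on segments, and satisfies $H_{\gamma P}(F)=H_P(\gamma^{-1}F)$ for $\gamma\in\SO(3)$.

Both parts of the next lemma adapt known arguments, cf.~\cite{GKRS,LL}.

\begin{lemma}\label{l:edges}
\textup{(a)} In a multitiling, the sum of $\eta_{P'}(F)$ over all tiles $P'$ is zero for every frame $F$.

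\textup{(b)} Let $P=-P$ be a three-dimensional rational polytope. Let $\mu:\SO(3,\qq)\to\zz_{\ge0}$ be nonzero and finitely supported, with $\sum_\gamma\mu(\gamma)H_{\gamma P}(F)=0$ for all $F$. Then $P$ has a periodic multitiling without repeated tiles.
\end{lemma}

\begin{proof}
Take a locally finite family of tiles, and a plane $\Pi$ normal to $v$. The jump of the covering multiplicity across $\Pi$ is the function $J=\sum_{P'}(1_{(P')^v}-1_{(P')^{-v}})$, almost everywhere on $\Pi$. The jump of $J$ across a line in $\Pi$ parallel to $u$ is the density of $\sum\eta_{P'}(F)$ on that line. This gives~(a), since multitilings are locally finite by a volume count.

For (b), let $\Lambda$ be a lattice containing the vertices of all $\gamma P$ with $\mu(\gamma)>0$. Choose a prime $M>\sum\mu(\gamma)$ and a homomorphism $\theta:\Lambda\to\zz/M$ which is nonzero on the primitive vectors parallel to their edges. Choose disjoint sets $I_\gamma\subset\zz/M$ of size $\mu(\gamma)$, and take the tiles $\gamma P+\lambda/M$ with $\theta(\lambda)\in I_\gamma$. This family is $\Lambda$-periodic, and its tiles have distinct centers.

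Suppose that a line contains an edge of a tile, and let $a\in\Lambda$ be a primitive vector along it. For each edge $e$ of $\gamma P$ parallel to $a$, the chosen translates of $e$ cover this line exactly $\mu(\gamma)|e|/|a|$ times. The density above is therefore $\sum\mu(\gamma)H_{\gamma P}(F)/|a|=0$. So $J$ is constant on each plane $\Pi$. The facets $(\gamma P)^{\pm v}$ have equal areas, and their chosen translates in $\Pi$ have equal densities. Hence $J$ has mean zero, so $J=0$, and the covering multiplicity is constant.
\end{proof}

\section{Polytope construction}

Fix $E$ and $N$ as in Proposition~\ref{p:geo}, and normalize $h$ by $\sum|h(g)|=1$. Our polytope is a Minkowski sum of many short segments and small truncated octahedra. The truncated octahedra record $h$. The segments carry their facets to positions which detect any variation in the density of tiles.

\subsection{The shape}
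Choose generic vectors $k_1,\dots,k_4$, so that any three are independent and the lines $\rr g^{-1}k_i$, $g\in E$, are all distinct. Let $Z=\sum[-k_i,k_i]$. Call a unit vector $v$ \emph{regular} if it is orthogonal to none of these lines. For such $v$, let $\pi_g(v)$ be the vertex $Z^{gv}$.

Consider tuples $A=(x,(A_g)_{g\in E})$ consisting of a real number and quadratic forms on $\rr^3$. Put
$$\|A\|=|x|+\sum_g\|A_g\|,\qquad \lambda_v(A)=x+\sum_gA_g(\pi_g(v)),$$
where the norm of a form is its largest absolute value on the unit sphere.

\begin{lemma}\label{l:shape}
For every $C_0$ there are regular vectors $v_1,\dots,v_r$, not necessarily distinct, such that $\sum_j|\lambda_{v_j}(A)|\ge C_0\|A\|$ for all $A$.
\end{lemma}

\begin{proof}
It suffices to show that $A=0$ when all $\lambda_v(A)$ vanish. Let $v$ cross the great circle orthogonal to $g^{-1}k_1$ at a generic point. Only $\pi_g$ changes, from $b-k_1$ to $b+k_1$, where $b=\pm k_2\pm k_3\pm k_4$. So the associated bilinear form satisfies $A_g(k_1,b)=0$. As the point goes around the circle, the three signs change one at a time. Hence $A_g(k_1,\cdot)=0$. The same holds for the other $k_i$, so $A_g=0$ for all $g$, and then $x=0$.
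\end{proof}

The constant $C_0$ will be chosen in Lemma~\ref{l:key}, and depends only on $Z$. After $v_1,\dots,v_r$ are fixed, we take a small $\ve>0$ with $1/\ve\in\zz$.

\subsection{The summands}
Let $O$ be the octahedron with vertices $\pm e_i$. For $|t|\le1$, let $Q_t$ be the convex hull of all permutations of $(\pm(4+t),\pm2,0)$. These truncated octahedra have a common normal fan and a common finite set of frames $\cF$. Moreover, $Q_0$ is a zonotope, and $Q_t+t'O=Q_{t+t'}$ for $0\le t'\le 1-t$. Thus $H_{Q_t}=tH_O$. Let $F_0\in\cF$ be the frame whose last two columns are $(1,1,-2)/\sqrt6$ and $v_0=(1,1,1)/\sqrt3$. Then $H_O(F_0)=2\sqrt2$.

Let $p$ be a large prime, and extend the $p$-adic absolute value to $\rr$. A nonzero $\xi\in\rr^3$, scaled to have $p$-adic norm one, reduces to a point $[\xi]$ of the projective plane over the residue field. The matrices in $E$ and $\cF$ are $p$-integral and stay distinct after reduction. They act on the conic $a\cdot a=0$. Distinct points of this conic are never orthogonal, and a line meets it at most twice.

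We choose the following data.
\begin{itemize}
\item For each $i\le4$, we take $1/\ve$ rational vectors $z$ with $|z-\ve k_i|\le\ve^2$ and with $[z]$ on the conic.
\item For each $j\le r$, we take a triple of half-turns $y$ with $|yv_0-v_j|\le\ve$. The axis of $y$ is spanned by an integer vector whose reduction $a_y$ lies on the conic. Let $\cY$ be the set of these $3r$ half-turns.
\end{itemize}
We require that
\begin{enumerate}
\item[(C1)] the points $[z]$ and $ga_y$, for $g\in E$ and $y\in\cY$, are all distinct;
\item[(C2)] no $a_y$ is orthogonal to the reduction of an edge direction or a facet normal of $Q_0$;
\item[(C3)] the points $F^{-1}a_y$, for $F\in\cF$ and $y\in\cY$, are all distinct.
\end{enumerate}
This is possible for large $p$. The conic has $p+1$ points over $\mathbb F_p$, and a nontrivial rotation fixes at most two of them. If we choose the points one at a time, each must avoid a set whose size is bounded independently of $p$. Finally, the integer vectors in a given residue class have dense directions. None of these choices depends on $h$.

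Given rational $c_y\in[-1,1]$, define
\begin{equation}\label{e:P}
P:=\sum_z[-z,z]+\ve\sum_{y\in\cY}\sum_{g\in E}g\,y\,Q_{c_yh(g)}.
\end{equation}
Then $P=-P$ is rational, and its normal fan does not depend on $h$ or on the $c_y$. For small $\ve$ it has more than $N$ vertices, because the $4/\ve$ segments are pairwise nonparallel. We let $P(h)$ be an integer dilate of $P$ with integer vertices.

\begin{lemma}\label{l:concrete}
One can compute the $c_y$ so that $\max|c_y|=1$ in each triple, and $P(h)$ is super concrete.
\end{lemma}

\begin{proof}
On lattice polytopes in $\rr^3$, both $\delta$ and $\DD$ are Minkowski additive and vanish on zonotopes \cite[\S\S2--3]{GP}. Extend $\delta$ to rational polytopes by homogeneity. Then
$$\delta(P)=\ve\sum_yc_yd_y,\qquad\text{where }\ d_y=\sum_gh(g)\,\delta(gyO).$$
Let $\alpha$ be the dihedral angle of $O$. The solid angles of $O$ at its points are $1$, $\frac12$, $\frac{\alpha}{2\pi}$ and $\frac\alpha\pi-\frac12$. By counting lattice points, we can thus compute $d_y$ as a rational combination of $1$ and $\alpha/\pi$. Hence the three numbers $d_y$ in each triple satisfy a nontrivial rational linear relation. Take its normalized coefficients as the $c_y$; then $\delta(P)=0$. Since $h$ is balanced, $\DD(P)=\ve\sum_yc_y\sum_gh(g)\,\DD(O)=0$. By Sydler's theorem~\cite{Syd}, a polytope in $\rr^3$ with zero Dehn invariant is scissors congruent to a cube.
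\end{proof}

\subsection{The facets}
We call the summand $\ve gyQ_{c_yh(g)}$ a \emph{block}, and $ga_y$ its \emph{label}. The label of $[-z,z]$ is $[z]$. The half-turn about a vector $w$ is $\xi\mapsto2\frac{w\cdot\xi}{w\cdot w}w-\xi$. Since $a_y\cdot a_y=0$, this gives the contraction familiar from ping-pong arguments~\cite{Tits}:
\begin{equation}\label{e:contract}
[y\xi]=a_y\quad\text{whenever}\quad a_y\cdot[\xi]\ne0.
\end{equation}
By (C2), all edge directions and facet normals of a block reduce to its label. By (C1), each edge direction of $P$ therefore comes from a unique summand. We say that a frame of $P$ \emph{belongs} to the summand from which its first column comes.

There are two kinds of facets. A facet normal of a block is not orthogonal to an edge of any other summand, since distinct labels are not orthogonal. The corresponding facet of $P$ is then a translate of a facet of the block. We call its frames \emph{pure}. They have the form $gyF'$ with $F'\in\cF$, and
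\begin{equation}\label{e:pure}
H_P(gyF')=\ve\,c_y\,h(g)\,H_O(F').
\end{equation}
Every other facet is a sum of edges of distinct summands. It is a parallelogram, since no three labels are collinear. We call its frames \emph{mixed}; on them $H_P$ vanishes.

\subsection{Rigidity}
The next estimate is the heart of the construction.

\begin{lemma}\label{l:key}
The constants $C_0$ and $\ve$ can be chosen, independently of $h$, so that for all absolutely summable families of numbers $t(\gamma)$ and quadratic forms $B_\gamma$, indexed by $\gamma\in\SO(3)$, we have
\begin{equation}\label{e:key}
\sum_{\Phi\in\SO(3)}\Bigl|\sum_\gamma\int\bigl(t(\gamma)+B_\gamma\bigr)\,d\eta_P(\gamma^{-1}\Phi)\Bigr|
\ \ge\ \ve\Bigl(\|th\|_1+\sum_\gamma\|B_\gamma\|\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $x=th$, so $x(\beta)=\sum_gt(\beta g^{-1})h(g)$, and put $\mathcal N=\|x\|_1+\sum\|B_\gamma\|$. Below, $C$ denotes constants depending only on $Z$. The estimates hold once $\ve$ is small in terms of $E$ and $v_1,\dots,v_r$, and $o(1)$ refers to $\ve\to0$, uniformly in $h$ and in the other choices. In particular, $P$ lies in the ball of radius $C$, and its edges have length at most $C\ve$.

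Each pair $(\gamma,F)$, with $F$ a frame of $P$, contributes one integral to the inner sum at $\Phi=\gamma F$. Write $\<\gamma\>=[\gamma^{-1}e_1]$. A summand is \emph{bad for} $\gamma$ if its label is orthogonal to $\<\gamma\>$. A pair $(\gamma,F)$ is \emph{bad} if $F$ belongs to such a summand, and \emph{good} otherwise. Similarly, $y\in\cY$ is \emph{bad for} $\beta$ if $a_y\cdot\<\beta\>=0$, and \emph{good} otherwise. The block indexed by $(g,y)$ is bad for $\gamma$ exactly when $y$ is bad for $\gamma g$. At most two summands are bad for each $\gamma$, and at most two $y$ are bad for each $\beta$.

\smallskip\noindent\emph{Bad pairs.}
First consider the terms with $t(\gamma)$. Only pure frames contribute. By \eqref{e:pure}, the pairs $(\beta g^{-1},gyF')$, $g\in E$, together contribute $\ve c_yx(\beta)H_O(F')$ at $\Phi=\beta yF'$, and they are either all good or all bad. So these bad terms have total $\ell^1$ norm at most $C\ve\|x\|_1$.

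Next fix $\gamma$. Its bad summands have at most twelve edge directions. They have a bounded number of pure frames, for each of which the integral of $B_\gamma$ is at most $C\ve\|B_\gamma\|$ in absolute value. For a mixed frame, we integrate $B_\gamma$ over opposite sides of a parallelogram with opposite signs. The result is at most $C\ve\ell\|B_\gamma\|$, where $\ell$ is the length of the other side. For a fixed edge direction, each other direction occurs in at most four such frames. Hence the lengths $\ell$ add up to at most $8\sum|k_i|+o(1)$. Altogether, the bad pairs contribute a function of $\Phi$ of $\ell^1$ norm at most $C\ve\mathcal N$.

\smallskip\noindent\emph{Good pairs.}
Call $\Phi=\beta yF_0$ a \emph{test frame} if $y$ is good for $\beta$. By \eqref{e:contract}, we then have $\<\Phi\>=F_0^{-1}a_y$. By (C3), $\Phi$ determines $y$ and $\beta$. By (C2), the third coordinate of $\<\Phi\>$ is nonzero.

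Let $(\gamma,F)$ be a good pair with $\gamma F=\Phi$. Suppose that $F=(u,w,v)$ is mixed. Let $z,z'$ be primitive integer vectors along the sides of its facet, with $z$ parallel to $u$. Modulo $p$ we have $z\cdot z\equiv z'\cdot z'\equiv0$ and $z\cdot z'\not\equiv0$. Hence $|z\times z'|^2=(z\cdot z)(z'\cdot z')-(z\cdot z')^2$ is a $p$-adic unit, and $v$ is $p$-integral. Let $\xi$ be $\gamma^{-1}e_1$ scaled to $p$-adic norm one. Then $|v\cdot\xi|_p\le1$. Since the pair is good, $z\cdot\xi$ is a unit, and $u=\pm z/\sqrt{z\cdot z}$ gives $|u\cdot\xi|_p>1$. So the third coordinate of $\<\gamma F\>=[(u\cdot\xi,w\cdot\xi,v\cdot\xi)]$ is zero, a contradiction.

Thus $F=gy'F'$ is pure, and $\<\Phi\>=F'^{-1}a_{y'}$ by \eqref{e:contract}. Now (C3) gives $y'=y$ and $F'=F_0$. The good pairs contributing at $\Phi$ are therefore exactly $(\beta g^{-1},gyF_0)$, $g\in E$.

Let $y$ lie in the $j$-th triple. The measure $\eta_P(gyF_0)$ has mass $2\sqrt2\,\ve c_yh(g)$ and total variation at most $C\ve$. Since $v_j$ is regular, \eqref{e:P} shows that it is supported within $o(1)$ of $\pm\pi_g(v_j)$. So the good pairs contribute
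$$2\sqrt2\,\ve\,c_y\,\lambda_{v_j}(A^\beta)+o(\ve)\sum_{g\in E}\|B_{\beta g^{-1}}\|,
\qquad\text{where }\ A^\beta=\bigl(x(\beta),\,(h(g)B_{\beta g^{-1}})_{g\in E}\bigr).$$
Sum the absolute values over all test frames. Each triple contains a $y$ with $|c_y|=1$, at most two $y$ are omitted for each $\beta$, and $|\lambda_v(A)|\le C\|A\|$. Moreover, $\sum_\beta\|A^\beta\|=\mathcal N$. By Lemma~\ref{l:shape}, the sum is at least $(C_0-C-o(1))\,\ve\mathcal N$.

After subtracting the bad pairs, we get a lower bound of the same form for the left side of \eqref{e:key}. Take $C_0=C+2$, and then take $\ve$ small.
\end{proof}

The last step shows that the centers of the tiles of each orientation have a spectral gap at the origin. This way of controlling densities comes from translational tilings, see~\cite{Kol}.

\begin{proof}[Proof of Proposition~\ref{p:geo}]
It remains to prove the equivalence, and we may work with $P$ in place of its dilate. Assume (i), with $\mu$ integer valued and supported in $\SO(3,\qq)$. By Minkowski additivity,
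$$\sum_\gamma\mu(\gamma)H_{\gamma P}(\Phi)=\ve\sum_yc_y\sum_\beta(\mu h)(\beta)\,H_O(y^{-1}\beta^{-1}\Phi)=0.$$
So Lemma~\ref{l:edges}(b) gives (ii). Clearly (ii) implies (iii).

Assume (iii). Since $P=-P$, we can write each tile as $\gamma P+\lambda$ with $\gamma\in\SO(3)$. Fix one such expression for each tile, and let $\Lambda_\gamma$ be the multiset of centers assigned to $\gamma$. By a volume count, the total number of centers in a unit ball is uniformly bounded. Let $\psi\ge0$ be a Schwartz function with $\psi(0)>0$, whose Fourier transform is supported in the ball of a small radius $\rho$. Put
$$u_\gamma(x)=\sum_{\lambda\in\Lambda_\gamma}\psi(x-\lambda),\qquad M=\sup_x\sum_\gamma\|D^2u_\gamma(x)\|.$$
Then $\sum_\gamma u_\gamma$ is bounded, and $M<\infty$. Convolving the identity of Lemma~\ref{l:edges}(a) with $\psi$, we get
\begin{equation}\label{e:smooth}
\sum_\gamma\int u_\gamma(x-\gamma z)\,d\eta_P(\gamma^{-1}\Phi)(z)=0\qquad\text{for all }x\text{ and }\Phi.
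\end{equation}

Let $P$ lie in the ball of radius $R$, and assume $\rho R\le1$. Fix a Schwartz function $\phi$ whose Fourier transform is $1$ on the unit ball, and put $\phi_\rho(x)=\rho^3\phi(\rho x)$. Then $u_\gamma=u_\gamma*\phi_\rho$, so $D^3u_\gamma=D^2u_\gamma*D\phi_\rho$. It follows that
\begin{equation}\label{e:bern}
\sum_\gamma\sup_{|z|\le R}\|D^3u_\gamma(x+z)\|\le M\int\sup_{|z|\le R}|D\phi_\rho(z+z')|\,dz'=O(\rho M).
\end{equation}

Fix $x$, and expand $u_\gamma(x-\gamma z)$ in \eqref{e:smooth} to second order in $z$. The constant term is $t(\gamma)=u_\gamma(x)$, and the quadratic term is $B_\gamma(z)=\frac12D^2u_\gamma(x)(\gamma z,\gamma z)$. The linear term integrates to zero, because the measures are even. Since $P$ has finitely many frames, \eqref{e:bern} bounds the sum of all remainders. Lemma~\ref{l:key} gives
$$\|th\|_1+\tfrac12\sum_\gamma\|D^2u_\gamma(x)\|\le C_P\,\rho M,$$
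with $C_P$ independent of $x$, $\psi$ and $\rho$. Take $\rho<1/(2C_P)$ and the supremum over $x$. We obtain $M=0$, and then $th=0$.

Thus each $u_\gamma$ is affine and bounded, hence equal to the constant $t(\gamma)$. If $\Lambda_\gamma$ is nonempty, evaluation at one of its points gives $t(\gamma)\ge\psi(0)$. As $\sum t(\gamma)<\infty$, the function $t$ has finite nonempty support. So $t$ is a positive annihilator of $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:main}]
For the theorem, take $P_m=P(h_m)$ and combine Propositions~\ref{p:alg} and~\ref{p:geo}. For the corollary, let $\cH$ be the halting set; undecidability is immediate. Suppose an obstruction missed only finitely many of the polytopes $P_m$ with $m\notin\cH$. Adding these to it as a finite list, we could enumerate the complement of $\cH$, which is impossible.
\end{proof}

\section{Final remarks and open problems}

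\subsection{}
Section~\ref{s:alg} is not needed if one only wants a super concrete counterexample. Let $Y$ be a rational rotation of infinite order. Then $1-Y$ has no positive annihilator, so $P(1-Y)$ does not multitile. This already gives the case $d=3$ of the conjecture in~\cite[\S5.4]{GP}, and contains Theorem~\ref{t:GP}.

\subsection{}
When $\cH$ is the halting set, the least multiplicity of a multitiling by $P_m$, $m\in\cH$, has no computable upper bound. Indeed, allow repeated tiles and fix $k$. By compactness, $P_m$ has no $k$-fold tiling if and only if, for some integer $R$, no finite family of tiles has covering multiplicity at most $k$ almost everywhere and exactly $k$ almost everywhere on $[-R,R]^3$. The number of relevant tiles is bounded by volume, so for each $R$ this is decidable by Tarski's theorem. A computable bound on $k$ would thus enumerate the complement of $\cH$. Our proof says nothing about any fixed $k$, such as $k=1$.

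\subsection{}
Linear systems over $\nn[T]$ were shown to be undecidable by Narendran~\cite{Nar}. We could not use this result, since an unspecified multiplicity removes all integrality constraints. Homogeneous positivity problems over commutative polynomial rings are governed by a local--global principle~\cite{EMT}, see also~\cite{Dong}. This is why we pass to a virtually free group in Proposition~\ref{p:alg}.

\subsection{}
Dimension three is the smallest possible in Theorem~\ref{t:main}. For every lattice polygon $P$, the integer translates of $P$ and $-P$ multitile the plane, because their edges cancel in pairs. We have not proved an analogue of the theorem for $d\ge4$. Taking prisms is not obviously enough, since copies of $P\times[0,1]$ with different axes may cancel along faces of codimension two. Can $P\times[0,1]$ multitile $\rr^4$ when $P$ does not multitile $\rr^3$?

\end{document}
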